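\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Bd}{\operatorname{Bd}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}

\begin{document}

\title{\large\bf CLOSED SYMPLECTIC 4-MANIFOLDS AS\\
4-FOLD BRANCHED COVERS OF RATIONAL SURFACES}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that every closed symplectic 4-manifold has a blow-up which is a simple 4-fold
covering of a rational ruled surface, branched over a symplectic surface with nodes and
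positive cusps. The covering determines the symplectic structure up to deformation. If the
degree is allowed to grow, all the nodes can be taken positive as well.
\end{abstract}

\section*{Introduction}

In low dimensions, branched coverings with very few sheets are enough to produce all
manifolds. Closed oriented 3-manifolds are 3-fold covers of $S^3$ (Hilden \cite{H76},
Montesinos \cite{M76}), and closed oriented smooth 4-manifolds are 4-fold covers of $S^4$
(Piergallini \cite{P95}). Loi and Piergallini \cite{LP01} showed that a geometric structure
can be carried along: up to diffeomorphism, the compact Stein surfaces are the covers of $B^4$
branched over positive braided surfaces, and three sheets suffice. Their method is to factor a
Lefschetz fibration through a covering. They observe that this fails in general when the base
is closed, and that nodes and cusps must then be admitted on the branch surface.

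The closed counterpart of their theorem concerns symplectic manifolds. Auroux \cite{A00} proved
that a closed symplectic 4-manifold $(X,\omega)$, with $[\omega]$ integral, is a symplectic
branched cover of $\CP^2$. The degree of his coverings is $k^2[\omega]^2$ with $k$ large, and
their branch curves may have negative nodes, which do not occur in complex geometry (see Auroux
and Katzarkov \cite{AK00}). Small degrees are available for special manifolds, such as
hyperelliptic Lefschetz fibrations (Siebert and Tian \cite{ST99}, Fuller \cite{F00}), or if
positivity is given up (Fuller \cite{F98}, Piergallini and Zuddas \cite{PZ21}). As far as we
know, no bound independent of $X$ has been obtained in the symplectic category. For algebraic
surfaces no such bound exists, even birationally: a smooth surface of degree $m\geq4$ in $\CP^3$
has no dominant rational map to $\CP^2$ of degree less than $m-2$ (see \cite{BDELU}).

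Here we show that, from the birational point of view, four sheets suffice for every closed
symplectic 4-manifold. Namely, a suitable blow-up of $X$ is a simple 4-fold covering of an
$S^2$-bundle over $S^2$, branched over a positive braided surface, and the covering induces the
given symplectic structure up to deformation. Thus the degree of irrationality, which is
unbounded for algebraic surfaces, is at most four in the symplectic category. The same method
gives coverings of a blow-up of $X$, of degree depending on $X$, with no negative nodes.

We start from a Donaldson pencil and lift its monodromy to the group of braids which are
liftable with respect to a 4-fold covering of $S^2$ by the fiber. The lifted relation fails by
some error. The first point is that this error is a product of cusps, nodes and blow-ups, with
arbitrary signs. Since the defining relations of the mapping class group other than braid and
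commutation relations are supported in genus three, this comes down to a fact on plane
quartics, whatever the genus of the fiber. The second point is that the negative cusps and
blow-ups can be traded for positive ones. For this we use a single 4-fold covering of $\CP^2$,
obtained by perturbing one which is branched over a conic and some of its tangent lines.

Several ideas come from earlier work. Lifting a presentation of the mapping class group to
braids is the method of Birman and Wajnryb \cite{BW85} for three sheets, continued by
Apostolakis \cite{Ap03} for four. Using one positive relation to make inverses positive is
familiar from the stable classifications of Kharlamov and Kulikov \cite{KK03} and Auroux
\cite{A05}. Compositions of coverings were perturbed to simple ones by Auroux and Katzarkov in
\cite{AK08}.

\medskip
Section \ref{fib/sec} describes the coverings we use, first geometrically and then in terms of
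braids. In section \ref{lift/sec} we lift the mapping class group (theorem \ref{lift/thm}), and
in section \ref{pos/sec} we correct the signs (proposition \ref{pos/thm}). Section
\ref{sym/sec} contains the resulting factorization of Lefschetz fibrations over closed surfaces
(theorem \ref{fact/thm}) and the main theorem (theorem \ref{main/thm}).

\section{Lefschetz fibrations\label{fib/sec}}

Manifolds are smooth and oriented, and $Y$ denotes a closed connected surface. All our
Lefschetz fibrations $f:X\to Y$ are positive and have closed connected fibers. We admit
null-homotopic vanishing cycles; they correspond to blow-ups at points of regular fibers. We
call $f$ {\sl allowable} if all its vanishing cycles are non-separating. When the fiber has
genus at least two, $f$ is determined up to isomorphism by its monodromy (see \cite{K80},
\cite{Ma96}).

A symplectic form on $X$ is {\sl compatible} with $f$ if it is positive on the fibers and tames,
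at each critical point, the complex structure of a chart in which $f(x,y)=xy$. By a theorem of
Gompf (see \cite{GS99}, \cite{G05}), compatible forms exist as soon as the fiber is non-zero in
real homology, and any two of them are deformation equivalent. A small symplectic blow-up of a
compatible form is compatible with the blown-up fibration.

\medskip
Let $\pi:Z\to Y$ be an oriented $S^2$-bundle. A {\sl positive braided surface} is a compact set
$S\subset Z$ which is a smooth surface transversal to the fibers, except at finitely many points
lying in distinct fibers. Near each of these points we require orientation preserving complex
coordinates $z$ on $Y$ and $w$ on the fibers, in which $S$ has one of the equations
$$w^2=z,\qquad w^2=z^3,\qquad w^2=z^2,\qquad w^2=\bar z^{\,2}.$$
The point is called respectively a {\sl twist point}, a {\sl cusp}, a {\sl positive node} or a
{\sl negative node}. So twist points and cusps are always positive. The projection $\pi$ orients
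$S$.

A covering $p:X\to Z$ branched over $S$ is {\sl simple} if the meridians of $S$ act as
transpositions, which are disjoint for the two branches at a node and generate a copy of
$\mathfrak S_3$ at a cusp. Then $X$ is a smooth manifold. At each point, $p$ is a local
diffeomorphism, or a fold $(z,y)\mapsto(z,y^2)$, or a cusp $(z,y)\mapsto(z,y^3+zy)$. Over a twist
point the fold takes the form $(x,y)\mapsto(z,w)=(4xy,x+y)$. We always assume that the preimages
of the fibers of $\pi$ are connected; for $Y=S^2$ this just means that $X$ is connected.

\begin{proposition}\label{sympl/thm}
Let $p:X\to Z$ be a simple covering branched over a positive braided surface $S$. Then
$f=\pi\circ p$ is a Lefschetz fibration, with one critical point over each twist point, and it
has compatible symplectic forms. There is a symplectic form $\Omega$ on $Z$, positive on the
fibers and on $S$, such that $p^*\Omega+\varepsilon\omega$ is a compatible symplectic form for
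every compatible $\omega$ and every small $\varepsilon>0$.
\end{proposition}

\begin{proof}
The first assertion is read off the local models. Let $\Omega_0$ be a closed 2-form on $Z$
positive on the fibers, and let $\omega_Y$ be an area form on $Y$. For $K$ large,
$\Omega=\Omega_0+K\pi^*\omega_Y$ is symplectic and tames the complex structures of the charts
$(z,w)$ at the exceptional points. It is also positive on $S$. Indeed, $\pi^*\omega_Y$ is
non-negative on $S$, and it is positive on all the tangent planes (including their limits at
the cusps) except at the twist points, where $\Omega_0$ is positive. The class $p^*[\Omega]$ is
positive on the fiber of $f$, so compatible forms $\omega$ exist.

At a ramification point, the kernel of $dp$ is the tangent plane to the fiber of $f$, or a
complex line if the point is critical for $f$. So $\omega$ is positive on it. As $\Omega$ is
positive on the image of $dp$, we have $p^*\Omega\wedge\omega>0$ near the ramification set. The
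form $(p^*\Omega)^2$ is non-negative, and positive away from that set. Hence
$(p^*\Omega+\varepsilon\omega)^2>0$ for small $\varepsilon>0$. Finally, $p^*\Omega$ is
non-negative on the fibers and on the complex lines at the critical points, which gives the
compatibility.
\end{proof}

The deformation class of $p^*\Omega+\varepsilon\omega$ is the symplectic structure {\sl induced}
by $p$. One can replace $\omega$ here by any closed form which is positive on the kernels of
$dp$, and these forms make up a convex set. So this is the usual symplectic structure of a
branched cover, as in \cite{A00}.

\medskip
We now pass to monodromies. Let $q:F\to S^2$ be a simple covering of degree $d\geq4$, with $F$
closed and connected of genus $g\geq3$, and let $B$ be its branch set. Denote by
$L\subset\Map(S^2,B)$ the group of the mapping classes which lift to $F$. Since $q$ has no
non-trivial automorphisms, lifts are unique and define a homomorphism $\lambda:L\to\Map F$.

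Let $a$ be an arc meeting $B$ exactly in its endpoints, and let $\sigma_a$ be the right-handed
half twist along it. The meridians of the endpoints, based on $a$, act as two transpositions.
According to whether these are equal, distinct and non-commuting, or disjoint, we call
$$\sigma_a\ \text{ a {\sl twist}},\qquad \sigma_a^3\ \text{ a {\sl cusp}},\qquad
\sigma_a^2\ \text{ a {\sl node}}.$$
All these elements belong to $L$. Cusps and nodes lie in $\ker\lambda$, while a twist lifts to the
right-handed Dehn twist along the loop contained in $q^{-1}(a)$ (cf.\ \cite{LP01},
\cite{AK00}). A twist is {\sl trivial} if $q^{-1}(S^2-a)$ has a component on which $q$ has
degree one. In this case the loop bounds a disk. We put
$$N=\text{the subgroup of $L$ generated by the cusps, the nodes and the trivial twists}.$$
It is a normal subgroup of $L$, contained in $\ker\lambda$.

\begin{lemma}\label{rel/thm}
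Suppose that $[A_1,B_1]\cdots[A_k,B_k]\,x_1\cdots x_n=1$ in $L$, where each $x_j$ is a twist, a
cusp, a node or the inverse of a node. Then there are an $S^2$-bundle $\pi:Z\to Y$ over the
surface of genus $k$ and a simple $d$-fold covering $p:X\to Z$ branched over a positive braided
surface, such that the monodromy of $\pi\circ p$ is obtained by applying $\lambda$ to the
relation. The negative nodes correspond to the inverse nodes among the $x_j$.
\end{lemma}

\begin{proof}
Over $Y$ minus $n$ disks, take the bundle with fiber $(S^2,B)$ and the given monodromy. By the
uniqueness of lifts, $q$ extends to a fiberwise covering of it. The four local equations above
have monodromies $\sigma_a,\sigma_a^3,\sigma_a^2,\sigma_a^{-2}$. So the bundle, the branch
surface and the covering extend over the disks by means of the local models.
\end{proof}

Conversely, a simple covering over $Y=S^2$ which restricts to $q$ on one fiber gives a relation
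$x_1\cdots x_n=1$ of this kind.

We will use the classical theorem of Clebsch and Hurwitz in the following form (see
\cite{Kl88}): {\sl two sequences of transpositions which generate $\mathfrak S_d$, and have the
same length and the same product, are related by Hurwitz moves}. In particular $q$ is determined
by $d$ and $g$, up to orientation preserving homeomorphisms.

\begin{lemma}\label{conj/thm}
Any two cusps are conjugate in $L$. The same is true for nodes, and for trivial twists.
\end{lemma}

\begin{proof}
Choose a system of meridians for $B$ whose first two members are the ones determined by the arc
$a$. After renumbering the sheets, their monodromies are $(1\,2),(2\,3)$ for a cusp, and
$(1\,2),(3\,4)$ for a node. The remaining transpositions generate the product of the symmetric
groups of their orbits. This group contains the product of the first two transpositions, hence
it contains both of them, and so it is $\mathfrak S_d$. For a trivial twist we may assume that
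the first two are $(d{-}1\ d),(d{-}1\ d)$ and that the others generate $\mathfrak S_{d-1}$.

In each case, Hurwitz moves bring the remaining transpositions to a standard sequence without
changing $a$. So two arcs of the same type can be completed to systems of meridians with the
same monodromies. A homeomorphism taking one system to the other is liftable and takes one arc
to the other.
\end{proof}

\section{Liftable braids\label{lift/sec}}

From now on $d=4$ or $d\geq6$. We put $q$ in the following form. The branch points lie on the
real line. First come $d-2$ points with monodromies $(2\,3),(3\,4),\dots,(d{-}1\ d)$. They are
followed by points $b_1,\dots,b_{2g+1}$ with monodromy $(1\,2)$, and then by $d-1$ more points
which make the product trivial.

For $h\leq g$, let $D_h$ be a round disk containing the first $d+2h-1$ points, that is, those up
to $b_{2h+1}$. The monodromy of $\Bd D_h$ is a $d$-cycle, so $F_h=q^{-1}(D_h)$ has genus $h$ and
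connected boundary. The complement of $F_g$ in $F$ is a disk. The half twist $\sigma_i$ along
$[b_i,b_{i+1}]$ lifts to the Dehn twist $\tau_i$ along a loop $c_i$, and $c_1,\dots,c_{2h}$ is a
chain which fills $F_h$.

\begin{theorem}\label{lift/thm}
There is a homomorphism $\Phi:\Map(F_g,\Bd F_g)\to L/N$ with the following properties:
\begin{enumerate}\itemsep0pt
\item[(a)] $\lambda\circ\Phi$ is the natural map to $\Map F$;
\item[(b)] the image of a right-handed Dehn twist along a non-separating loop is represented by
a twist;
\item[(c)] the image of the Dehn twist along $\Bd F_g$ is trivial.
\end{enumerate}
\end{theorem}

The proof rests on two lemmas. Both use the standard local coordinates on spaces of branched
coverings, which come from the Riemann existence theorem. Namely, the coverings close to a given
one are obtained by deforming independently its germs $y^k$ at the critical points to
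$y^k+a_{k-2}y^{k-2}+\dots+a_0$. In these coordinates the non-simple coverings form a
hypersurface. At a generic point of it, either there is one critical point with $k=3$, or two
simple critical points have the same value. The monodromies of the corresponding meridians are a
cusp and a node.

Let $L_h$ be the group of the braids in $D_h$ which lift to homeomorphisms of $F_h$ fixing the
boundary, and let $\lambda_h:L_h\to\Map(F_h,\Bd F_h)$ be the lifting homomorphism. Extension by
the identity maps $L_h$ to $L$.

\begin{lemma}\label{low/thm}
For $h=2$ and $h=3$, the homomorphism $\lambda_h$ is onto, and its kernel is generated by cusps
and nodes.
\end{lemma}

\begin{proof}
Let $\cM$ be the moduli space of the triples $(C,P,v)$, where $C$ is a closed Riemann surface of
genus $h$ and $v$ is a non-zero tangent vector at $P\in C$. It is a complex manifold with
fundamental group $\Map(F_h,\Bd F_h)$. Let $\cH$ be the manifold of the quadruples
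$(C,P,v,\varphi)$, where $\varphi$ is holomorphic on $C-\{P\}$ and has leading term $z^{-d}$ at
$P$, in a coordinate with $dz(v)=1$. Let $\cU\subset\cH$ be the dense open set where $\varphi$
has $d+2h-1$ distinct finite critical values.

Taking critical values makes $\cU$ into a covering space of the configuration space of
$d+2h-1$ points in $\C$. The vector $v$ numbers the sheets near infinity, so the fiber is the
set of the sequences of transpositions whose product is a fixed $d$-cycle. Therefore $\cU$ is
connected, $\pi_1(\cU)=L_h$, and $\lambda_h$ is the composition
$$\pi_1(\cU)\longrightarrow\pi_1(\cH)\longrightarrow\pi_1(\cM).$$
The first map is onto, and its kernel is generated by the meridians of $\cH-\cU$, which are cusps
and nodes. We must show that the second map is an isomorphism.

If $d\geq2h$, the Riemann--Roch theorem gives $h^0(dP)=d-h+1$ and $h^0((d-1)P)=d-h$ for all
$(C,P)$. Then $\cH\to\cM$ is a bundle of affine spaces and we are done.

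The remaining case is $h=3$, $d=4$. Let $\cW\subset\cM$ be the hypersurface where $P$ is a
Weierstrass point. It is irreducible, since it is the closure of the set of the smooth plane
quartics with a flex at $P$. Outside $\cW$ the function $\varphi$ exists and is unique up to an
additive constant. So the part $\cH^\circ$ of $\cH$ lying over $\cM-\cW$ is an affine line bundle,
and $\pi_1(\cH^\circ)=\pi_1(\cM-\cW)$. This group maps onto $\pi_1(\cH)$, because $\cH-\cH^\circ$
is a proper analytic subset of the connected manifold $\cH$. It also maps onto $\pi_1(\cM)$, with
kernel normally generated by one meridian of $\cW$. Hence it is enough to find a meridian of
$\cW$ whose lift to $\cH^\circ$ bounds a disk in $\cH$.

For small $t,u\in\C$ consider the smooth quartic
$$C_{t,u}:\quad y-y^4=t\,x^2+u\,x^3+x^4,$$
with $P=(0,0)$ and $v=\partial/\partial x$. The Wronskian of $1,x,y$ at $P$ is $2t$. So this
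family meets $\cW$ transversally along $t=0$ for $u\neq0$, and nowhere outside $t=0$. It follows
that the loop $|t|=\varepsilon$, $u=0$ is a meridian of $\cW$. On $C_{t,0}$ we have the function
$$\varphi_t=\frac{y+t\,x^2+t^2}{y^2}=\frac{1-y^3-t\,x^2y^2}{x^4}\,.$$
By the first expression it is regular where $y\neq0$, including the points at infinity. By the
second it is regular at the finite points with $x\neq0$, and its leading term at $P$ is $x^{-4}$.
This holds also for $t=0$. Thus $(C_{t,0},P,v,\varphi_t)$, for $|t|\leq\varepsilon$, is the
required disk.
\end{proof}

\begin{lemma}\label{bd/thm}
The element $(\sigma_1\cdots\sigma_{2g})^{4g+2}$ belongs to $N$.
\end{lemma}

\begin{proof}
This element is the square of the Dehn twist along a circle which separates
$b_1,\dots,b_{2g+1}$ from the other $2d-3$ branch points. The monodromies of the latter generate
$\mathfrak S_d$, and their product is a transposition.

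Let $V$ be the affine space of the pairs of monic polynomials $(R,Q)$ of degrees $d$ and $d-2$,
and put $\varphi=R/Q$. For a generic pair, $\varphi$ is a simple covering of degree $d$, with
$2d-3$ finite critical values and a simple critical point at $z=\infty$. Let $V^\circ\subset V$
be the set of these pairs. Replace the branch point $\infty$ of $\varphi$ by a small fixed cluster
of $2g+1$ points, all with the same monodromy as $\infty$. By the theorem of Clebsch and Hurwitz,
we can identify the result with $q$, so that the cluster is $b_1,\dots,b_{2g+1}$.

The motion of the finite critical values defines a homomorphism $\pi_1(V^\circ)\to L$. Indeed,
the normalization $\varphi\sim z^2$ trivializes the family of coverings near $z=\infty$, which is
the only place where we have modified them. Along the loop
$e^{2i\theta}\varphi(e^{-i\theta}z)$, $0\leq\theta\leq2\pi$, the finite critical values rotate
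rigidly twice. So our element, or its inverse, is in the image of this homomorphism.

Since $V$ is simply connected, $\pi_1(V^\circ)$ is generated by meridians of generic points of
the hypersurface $V-V^\circ$. Where $R$ and $Q$ are coprime, the local coordinates above give
three possibilities. Two of them are the usual ones, with a cusp or a node as monodromy. In the
third, $Q$ has a double root. Then one critical value goes once around the cluster, and its
transposition is disjoint from that of the cluster. This braid is a product of $2g+1$ nodes.

It remains to consider the resultant hypersurface, which is irreducible. At a generic point of
it, $R$ and $Q$ have one common simple root $z_0$. Their quotient $\varphi_0$ is a generic
function of degree $d-1$, and $\varphi_0(z_0)$ is a regular value of it. A transversal disk is
given by $\varphi_0+c/(z-z_0)$. For small $c$ this has two new critical values, approximately
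$\varphi_0(z_0)\pm2\sqrt{c\,\varphi_0'(z_0)}$, at which one new sheet is attached. So the
monodromy of the meridian is a trivial twist. Hence the whole image of $\pi_1(V^\circ)$ lies
in $N$.
\end{proof}

\begin{proof}[Proof of theorem \ref{lift/thm}]
Let $c_0\subset F_2$ be a boundary component of a regular neighborhood of $c_1\cup c_2\cup c_3$,
and let $\tau_0$ be the Dehn twist along it. By Wajnryb's theorem (\cite{W83}; see \cite{FM12},
theorem 5.3), $\Map(F_g,\Bd F_g)$ has a presentation with generators $\tau_0,\dots,\tau_{2g}$ and
the following relations. Two generators commute if their loops are disjoint, and satisfy the
braid relation if their loops meet. In addition there are a chain relation and a lantern
relation, which involve only $\tau_0,\dots,\tau_6$.

By lemma \ref{low/thm} we can choose $\sigma_0\in L_2$ with $\lambda_2(\sigma_0)=\tau_0$. We
claim that $\tau_i\mapsto\sigma_i$ respects the relations modulo $N$. A relation among
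$\tau_0,\dots,\tau_6$ holds already in $\Map(F_3,\Bd F_3)$, since this group injects into
$\Map(F_g,\Bd F_g)$. The corresponding word in $\sigma_0,\dots,\sigma_6$ is then in
$\ker\lambda_3$, hence in $N$ by lemma \ref{low/thm}. The other relations involve some $\tau_i$
with $i\geq7$, and they hold in $L$ itself. In fact $\sigma_1,\dots,\sigma_{2g}$ are standard
braid generators, and $\sigma_i$ is supported outside $D_2$ for $i\geq7$.

This defines $\Phi$, and (a) holds on the generators. Any Dehn twist as in (b) is conjugate to
$\tau_1$, so its image is represented by a conjugate of the twist $\sigma_1$. Finally, the
boundary twist equals $(\tau_1\cdots\tau_{2g})^{4g+2}$, so (c) is lemma \ref{bd/thm}.
\end{proof}

\section{Positivity\label{pos/sec}}

An element of $N$ may involve inverses of cusps and of trivial twists, which are not admitted in
lemma \ref{rel/thm}. We show that they are never needed.

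\begin{proposition}\label{pos/thm}
Let $g\geq3$.
\begin{enumerate}\itemsep0pt
\item[(a)] If $d=4$, every element of $N$ is a product of cusps, trivial twists, nodes and
inverses of nodes.
\item[(b)] If $d$ is large enough, depending on $g$, every element of $N$ is a product of cusps,
trivial twists and nodes.
\end{enumerate}
\end{proposition}

\begin{proof}
In each case, the products in question form a submonoid $N^+\subset N$ which is invariant under
conjugation in $L$. If $x_1\cdots x_n=1$ with all the $x_j$ in $N^+$, then a cyclic permutation
shows that $x_j^{-1}\in N^+$ for every $j$. By lemma \ref{conj/thm}, it is therefore enough to
find one relation among the admitted factors in which a cusp and a trivial twist occur, and in
case (b) also a node. We obtain it as the monodromy of a covering over $Y=S^2$. Any simple
covering with the right degree and genus can serve as its fiber.

\smallskip
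(a) Let $x:C\to\CP^1$ be a double covering branched over $a_1,\dots,a_{2g+2}\in\C^*$, chosen so
that the products $a_ia_j$ with $i\leq j$ are distinct. For $s\in\C^*$, the function
$$w=\varphi_s=x+s/x$$
has degree 4 on $C$. We regard it as a map to the fiber over $s$ of the $S^2$-bundle
$Z\to\CP^1$ with fiber coordinate $w$ for $s\neq\infty$ and $w/s$ for $s\neq0$. In this way $Z$ is
a blow-up of $\CP^2$. After blowing up the two points of $\{0\}\times C$ with $x=0$ and the two
points of $\{\infty\}\times C$ with $x=\infty$, we get a 4-fold branched covering of $Z$ by a
blow-up of $\CP^1\times C$.

The branch set consists of the lines $w=a_i+s/a_i$ and of the conic $w^2=4s$. There is one fold
over a generic point of a line, but there are two folds over a generic point of the conic. So the
covering is not simple, and we will separate these two folds. The lines are transversal to the
fibers. Two of them cross at $s=a_ia_j$, in a positive node with disjoint transpositions. The
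special points of the conic are of two kinds.

The $i$-th line meets the conic only at $s=a_i^2$, where it is tangent to it. Over this point the
covering has the local form $w=y^4+c(s)y^2+e(s)$, where $c$ has a simple zero at $a_i^2$. We
replace it by
$$w=y^4+c(s)\,y^2+\varepsilon y+e(s)$$
with $\varepsilon\neq0$ small. The new branch curve has three cusps, where
$8c^3+27\varepsilon^2=0$. It has no nodes, because a quartic polynomial without cubic term which
takes the same value at two distinct critical points is even.

The conic is tangent to the fibers at $s=0$ and $s=\infty$. Over the first of these points the
covering consists of two disjoint copies of the model $\{xy=s\}$, $w=x+y$. We add $\varepsilon$ to
$w$ in one of the copies. The new branch curves $w^2=4s$ and $(w-\varepsilon)^2=4s$ have one twist
point each, and they cross in one positive node with disjoint transpositions. Both twists are
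trivial, since the exceptional spheres are mapped with degree one onto the fiber. We do the same
at $s=\infty$.

Near the boundary of a small neighborhood of a special point, these changes amount to slight
displacements of the folds in the $w$-direction. Over the rest of the conic, the folds form an
unbranched double covering of it. We extend the displacement to this double covering in a smooth
and generic way, and we cut off the displacement of the lines. The displaced branches remain
transversal to the fibers. They cross each other transversally at finitely many points, with
disjoint transpositions, and these points are nodes of either sign. After a small isotopy which
puts the exceptional points in standard form and in distinct fibers, we have a simple covering
branched over a positive braided surface. It has $3(2g+2)$ cusps and four twist points, all with
trivial twists. Its monodromy is the required relation.

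\smallskip
(b) Embed a curve $C$ of genus $g$ by a complete linear system of large degree $d$, and project
it generically to $\CP^2$. The dual curve then has only ordinary nodes and cusps, and both occur
by the Pl\"ucker formulas. Let $\ell$ be a generic line, and project $C$ from a point $s$ varying
in $\ell$. This is a holomorphic family of coverings of degree $d$, whose branch set is the dual
curve in the dual plane blown up at $\ell$. It has a positive node when $s$ lies on a bitangent,
and a cusp when $s$ lies on a flex line. When $s$ lies on the curve the degree drops by one, and
we get a trivial twist as at the end of the proof of lemma \ref{bd/thm}. There are no other
degenerations, so the monodromy is the required relation.
\end{proof}

\section{Symplectic 4-manifolds\label{sym/sec}}

We can now extend the factorization of \cite{LP01} to fibrations over closed surfaces, keeping
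the branch surface positive.

\begin{theorem}\label{fact/thm}
Let $f:X\to Y$ be an allowable Lefschetz fibration of genus $g\geq3$ over a closed surface, and
assume that it has a section. After blowing up finitely many points in distinct regular fibers,
$f$ factors as $\pi\circ p$, where $\pi:Z\to Y$ is an $S^2$-bundle and $p$ is a simple 4-fold
covering branched over a positive braided surface. For every large enough $d$, depending only on
$g$, there is also such a factorization with $p$ of degree $d$ and with no negative nodes.
\end{theorem}

\begin{proof}
The section lifts the monodromy of $f$ to a relation
$$[\alpha_1,\beta_1]\cdots[\alpha_k,\beta_k]\,\delta_1\cdots\delta_n=\delta^{\,m}$$
in $\Map(F_g,\Bd F_g)$. Here $k$ is the genus of $Y$, the $\delta_j$ are right-handed Dehn twists
along non-separating loops, $\delta$ is the boundary twist and $m$ is an integer. We apply the
homomorphism $\Phi$ of theorem \ref{lift/thm}. Let $A_i,B_i\in L$ represent
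$\Phi(\alpha_i),\Phi(\beta_i)$, and let $x_j$ be a twist representing $\Phi(\delta_j)$. Since
$\Phi(\delta)=1$, the element
$$\nu=[A_1,B_1]\cdots[A_k,B_k]\,x_1\cdots x_n$$
belongs to $N$. Write $\nu^{-1}=x_{n+1}\cdots x_r$ as in proposition \ref{pos/thm}, using part
(a) for the first statement and part (b) for the second. Then lemma \ref{rel/thm} applies to
$$[A_1,B_1]\cdots[A_k,B_k]\,x_1\cdots x_r=1$$
and gives a covering $p$. By theorem \ref{lift/thm}(a), the monodromy of $\pi\circ p$ is that of
$f$, followed by one null-homotopic vanishing cycle for each trivial twist among
$x_{n+1},\dots,x_r$. Hence $\pi\circ p$ is isomorphic to a blow-up of $f$.
\end{proof}

\begin{theorem}\label{main/thm}
Let $(X,\omega)$ be a closed connected symplectic 4-manifold. Then:
\begin{enumerate}\itemsep0pt
\item[(a)] some blow-up of $X$ is a simple 4-fold covering of an $S^2$-bundle over $S^2$,
branched over a positive braided surface;
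\item[(b)] some blow-up of $X$ is a simple covering of an $S^2$-bundle over $S^2$, branched over
a positive braided surface with no negative nodes.
\end{enumerate}
In both cases the branch surface is symplectic, and the symplectic structure induced by the
covering is deformation equivalent to the blow-up of $\omega$.
\end{theorem}

\begin{proof}
After a small deformation and a rescaling, we can assume $[\omega]$ integral. By Donaldson's
theorem \cite{D99}, $X$ has Lefschetz pencils with symplectic fibers of arbitrarily large genus,
and all the fibers can be taken irreducible (see Smith \cite{S01}). Blowing up the base points,
we get an allowable Lefschetz fibration over $S^2$ of genus at least three. The exceptional
spheres are sections of it, and the blow-up of $\omega$ is compatible with it.

Theorem \ref{fact/thm} factors a further blow-up of this fibration through a covering as in (a)
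or (b). By proposition \ref{sympl/thm}, the branch surface is symplectic and the induced
structure is compatible with the blown-up fibration. So is the corresponding blow-up of $\omega$.
Hence the two are deformation equivalent.
\end{proof}

Together with proposition \ref{sympl/thm}, this gives a topological characterization in the
style of the one for Stein surfaces.

\begin{corollary}\label{char/thm}
For a closed connected oriented smooth 4-manifold $X$, the following statements are equivalent:
\begin{enumerate}\itemsep0pt
\item[(a)] some $X\,\#\,k\,\overline{\CP}{}^2$ has a symplectic structure inducing its
orientation;
\item[(b)] some $X\,\#\,k\,\overline{\CP}{}^2$ is a simple 4-fold covering of an $S^2$-bundle
over $S^2$, branched over a positive braided surface;
\item[(c)] some $X\,\#\,k\,\overline{\CP}{}^2$ is a simple covering of an $S^2$-bundle over
$S^2$, branched over a positive braided surface with no negative nodes.
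\end{enumerate}
\end{corollary}

\begin{remark}\rm
In case (b) of theorem \ref{main/thm}, the branch surface is a complex curve near its exceptional
points, for complex structures tamed by $\Omega$, and it is symplectic elsewhere. So it is
pseudo-holomorphic for some almost complex structure tamed by $\Omega$. We do not know whether
the properties in (a) and (b) can be achieved by the same covering, and we make no claim about
coverings defined on $X$ before blowing up.
\end{remark}

\begin{remark}\rm
The number four in theorem \ref{main/thm}(a) cannot be replaced by two. Suppose that a blow-up
$X$ of $T^4$ were a double cover of a rational surface $Z$. The covering involution would act as
$-1$ on $H^1(X;\mathbb R)$, because $b_1(Z)=0$. So the products of classes of degree one would be
invariant and would come from $H^2(Z;\mathbb R)$. But they span a subspace of signature $(3,3)$,
while $b_2^+(Z)=1$. Hence the best universal degree is three or four. We do not know whether
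three sheets are always enough.
\end{remark}

\end{document}
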